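# Counterexamples to the Converse Theorem for GL(n) with Twists of Rank up to cn

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that there is an absolute constant $c>0$ such that twists by all cusp forms of rank at most $cn$ do not suffice in the converse theorem for $\mathrm{GL}(n)$ over $\mathbb Q$, even if automorphy is only asked for at almost all places.

## 1. Introduction

Let $\mathbb A$ be the adeles of $\mathbb Q$ and let $\Pi=\otimes_v\Pi_v$ be an irreducible admissible representation of $\mathrm{GL}_n(\mathbb A)$. We always assume that its central character is trivial on $\mathbb Q^\times$ and that its Euler product converges in some half-plane. For a cuspidal automorphic representation $\tau$ of $\mathrm{GL}_r(\mathbb A)$, said to have *rank* $r$, put
$$\Lambda(s,\Pi\times\tau)=\prod_vL(s,\Pi_v\times\tau_v),\qquad \varepsilon(s,\Pi\times\tau)=\prod_v\varepsilon(s,\Pi_v\times\tau_v,\psi_v).$$
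The twist by $\tau$ is *nice* if $\Lambda(s,\Pi\times\tau)$ and $\Lambda(s,\tilde\Pi\times\tilde\tau)$ continue to entire functions, are bounded in vertical strips and satisfy
$$\Lambda(s,\Pi\times\tau)=\varepsilon(s,\Pi\times\tau)\Lambda(1-s,\tilde\Pi\times\tilde\tau).$$
We call $\Pi$ *quasi-automorphic* if it agrees with an automorphic representation at all but finitely many places.

Converse theorems deduce automorphy from nice twists. For $n=2$ character twists suffice, by Weil [W] and Jacquet and Langlands [JL]. Steiner [St] showed that in prime level $p$ Weil's theorem needs moduli up to about $\sqrt{p/3}$. For larger $n$ the corresponding question concerns the rank. Character twists still suffice for $n=3$ [JPSS1], and Cogdell and Piatetski-Shapiro [CPS] proved that ranks up to $n-2$ suffice for every $n\ge3$.

Two conjectures are stated in [CPS, §8]. The first, due to Jacquet, is that ranks up to $[n/2]$ suffice. The second is that character twists alone force $\Pi$ to be quasi-automorphic. The weaker conclusion is necessary there, because Piatetski-Shapiro had made non-automorphic examples for $n\ge4$ by changing finitely many local components. The local analogue of Jacquet's conjecture is a theorem [Ch, JLi], and its sharpness is studied in [A]. Local examples, however, say nothing about quasi-automorphy. We show that the second conjecture fails, and that it still fails when twists of rank proportional to $n$ are allowed.

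**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $m\ge1$, $0<\theta\le\frac1{20}$ and $n\ge Cm/\theta$. Then there is a unitary generic representation $\Pi$ of $\mathrm{GL}_n(\mathbb A)$, unramified at every place, with trivial central character and with Satake parameters of modulus at most $p^\theta$, such that*

1. *the twist of $\Pi$ by every cuspidal automorphic representation of rank at most $m$ is nice;*
2. *$\Pi$ is not quasi-automorphic.*

*If $\theta<1/(m^2+1)$, then $\Pi$ can be taken to be tempered at every place.*

For $n\geq 3$, let $m(n)\ge1$ be the least rank such that niceness of all twists up to that rank implies quasi-automorphy. We know of no published non-trivial lower bound for $m(n)$. Taking $\theta=\frac1{20}$ and using [CPS] determines its order of magnitude.

**Corollary 2.** *There is an absolute constant $c>0$ such that $cn\le m(n)\le n-2$ for all $n\ge3$.*

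**Remark 3.** We have not computed $c$, and the proof does not reach the value $\frac12$ in Jacquet's conjecture. That value is suggested by the following heuristic, in the spirit of the count in [St]. About $Q^{m+1}$ twists have analytic conductor at most $Q$, and they constrain the coefficients near $x$ when $Q^n\le x^2$. This gives $x^{2(m+1)/n}$ conditions on $x/\log x$ primes.

We construct the Euler factors of $\Pi$ as a fixed point. On each range of primes, the traces of the Satake parameters are linear combinations of Hecke eigenvalues of twists of small conductor. The combinations are chosen to impose the functional equations of those twists. Choosing Euler factors to prescribe analytic behaviour goes back to work on Helson zeta functions [Se, BR], where no functional equation is imposed.

The main difficulty is that neither the Ramanujan conjecture nor the absence of exceptional zeros is known for the twists. We deal with both through Theorem 6, a density and repulsion theorem for Rankin–Selberg zeros and for poles of local factors. Its exponents are linear in $m$, whereas the log-free density estimate of Pascadi and Thorner [PT] has an exponent cubic in $m$. Its proof uses Gallagher's method as developed in [ST, BTZ], and the positivity and counting ideas of [LP, PT]. It also uses Thorner's combination [T] of two power sum inequalities, which builds on [LMO, Mo].

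## 2. Notation and Preliminaries

Fix $m$ and put $\eta=1/(m^2+1)$. Implied constants are absolute unless a dependence is indicated.

A *point* is a unitary cuspidal automorphic representation $\pi$ of rank at most $m$. Its *line* consists of the points $\pi_t=\pi\otimes|\det|^{it}$, $t\in\mathbb R$. We put $d(\pi_t,\pi_{t'})=|t-t'|$, and $d=\infty$ for points on different lines. Let $q_\pi$ be the conductor, and write $L(s,\pi_\infty)=\prod_l\Gamma_{\mathbb R}(s+\nu_l)$ and $\log L(s,\pi_p)=\sum_j a_\pi(p^j)p^{-js}/j$. With $C(\pi)=q_\pi\prod_l|3+\nu_l|$ we have
$$|\log C(\pi_t)-\log C(\pi)|\le m\log(1+|t|).\tag{1}$$
Let $\mathcal A(Q)$ be the set of points with $C(\pi)\le Q$, and put $\mathcal L=m\log Q$. Throughout, $Q$ is large in terms of $m$.

Each $\pi_p$ is induced from representations $\Delta_l|\det|^{s_l}$, with $\Delta_l$ unitary and square-integrable and $s_l$ real. This multiset is invariant under $s_l\mapsto-s_l$. By [LRS, MS],
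$$\eta_p(\pi):=\tfrac12-\max_l|s_l|\ge\eta,$$
and the same holds at infinity, so that $\operatorname{Re}\nu_l\ge\eta-\frac12$. Local Rankin–Selberg factors are multiplicative in these data [JPSS2]. The factor $L(s,\Delta\times\tilde\Delta')$ equals $1$ unless $\Delta=\mathrm{St}_a(\rho)|\det|^{it}$ and $\Delta'=\mathrm{St}_b(\rho)|\det|^{it'}$ for one unitary supercuspidal $\rho$. In that case
$$L(s,\Delta\times\tilde\Delta')=\prod_{l=1}^{\min(a,b)}\big(1-p^{-g(s+i(t-t')+(a+b)/2-l)}\big)^{-1},\tag{2}$$
where $g\le\operatorname{rank}\rho$ is the number of unramified characters fixing $\rho$.

For points $\sigma,\pi$ let $F_{\sigma,\pi}(s)$ be the finite part $L(s,\sigma\times\tilde\pi)$. We use the following standard facts, for which see [JS, Sh] and the summaries in [ST, BTZ].

- The Euler product converges absolutely for $\operatorname{Re}s>1$, and there are no zeros with $\operatorname{Re}s\ge1$.
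- The function has order one and satisfies the usual functional equation. It is entire except for a simple pole at $1+it$ when $\pi=\sigma_t$.
- For $\sigma,\pi\in\mathcal A(Q)$ its analytic conductor at height $t$ is at most $e^{O(\mathcal L)}(1+|t|)^{m^2}$.

Also $\log F_{\sigma,\pi}\ll_m1$ for $\operatorname{Re}s\ge3$. So by convexity, for $h\ge1$ and on the lines $\operatorname{Re}s=\frac12$ and $\operatorname{Re}s=-h$,
$$F_{\sigma,\pi}(s)\ll_{m,h}\big(e^{\mathcal L}(1+|\operatorname{Im}s|)^{m^2}\big)^{O(h)}.\tag{3}$$

A *local probe* is a pair $\pi=(p,\Delta)$ with $\Delta$ unitary and square-integrable on $\mathrm{GL}_r(\mathbb Q_p)$, $r\le m$. For such a pair put
$$C(\pi)=p,\qquad F_{\sigma,\pi}(s)=L(s-\tfrac12,\sigma_p\times\tilde\Delta)^{-1},\qquad F_{\pi,\pi}(s)=L(s-1,\Delta\times\tilde\Delta).$$
Here $F_{\sigma,\pi}$ is a polynomial in $p^{-s}$ of degree at most $m$, and its zeros have real part at most $1-\eta$. A *probe* is a point or a local probe.

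Write $-F'_{\sigma,\pi}/F_{\sigma,\pi}=\sum_N\Lambda_{\sigma,\pi}(N)N^{-s}$ and $\Lambda_{\pi,\sigma}=\overline{\Lambda_{\sigma,\pi}}$. For local probes at different primes put $\Lambda=0$. The $p^j$-th coefficient arising from (2) is
$$g1_{g\mid j}\,p^{-ij(t-t')}\log p\sum_l\big(1_{l\le a}p^{-j(a-l)/2}\big)\big(1_{l\le b}p^{-j(b-l)/2}\big).$$
Hence, as in [LP], **each matrix $(\Lambda_{\sigma,\pi}(N))$ is positive semidefinite**, when it is indexed by points and at most one local probe for each prime. Every use of Cauchy–Schwarz below refers to this. If $p\nmid q_\pi$ for a point $\pi$, then $\Lambda_{\sigma,\pi}(p^j)=a_\sigma(p^j)\overline{a_\pi(p^j)}\log p$.

A *zero of the probe $\pi$* is a pair $(\sigma,\delta)$, with $\sigma$ a point and $\delta>0$, such that $F_{\sigma,\pi}(1-\delta)=0$. We count with multiplicity and include trivial zeros. The zero *lies in* $\mathcal A(Q)$ if $\sigma$ does. A complex zero $1-\delta+i\gamma$ of $F_{\sigma,\pi}$ is thus the zero $(\sigma_\gamma,\delta)$ of $\pi$. If $\pi$ is a point with the zero $(\sigma,\delta)$, then $\sigma$ has the zero $(\pi,\delta)$ and $\pi_t$ has the zero $(\sigma_t,\delta)$.

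We quote two power sum inequalities [M, pp. 94 and 173].

**Theorem 4** (Sós–Turán; Lagarias–Montgomery–Odlyzko). *Let $z_1,z_2,\dots$ be complex numbers with $|z_1|$ maximal and non-zero.*

1. *If there are at most $M$ of them, then $|\sum z_l^j|\ge(|z_1|/50)^j$ for some integer $j\in[M,2M]$.*
2. *If $\sum|z_l|<\infty$, then $\operatorname{Re}\sum z_l^j\ge|z_1|^j/8$ for some integer $1\le j\le24\sum|z_l/z_1|$.*

For $0<r\le10^5$ put
$$B=1+r\mathcal L,\qquad z_\rho=\frac r{1+r-\rho},\qquad S_j(\sigma,\pi)=r\sum_N\frac{\Lambda_{\sigma,\pi}(N)}{N^{1+r}}\frac{(r\log N)^j}{j!}.$$

**Lemma 5.** *Let $\sigma\in\mathcal A(Q)$ and let $\pi$ be a probe with $C(\pi)\le Q$. Let $\rho$ run over the zeros of $F_{\sigma,\pi}$. Let $z_*$ be the value of $z_\rho$ at the pole, or $0$ if there is none.*

1. *$S_j(\sigma,\pi)=z_*^{j+1}-\sum z_\rho^{j+1}$ for $j\ge1$.*
2. *If $\pi$ is a point, then $\operatorname{Re}S_0(\sigma,\pi)+\sum_{\rho\text{ non-trivial}}\operatorname{Re}z_\rho\le\operatorname{Re}z_*+O(r\mathcal L)$.*
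3. *$\sum|z_\rho|^2\ll B$, and $S_j(\pi,\pi)\ll B$ for all $j\ge0$.*

*Proof.* The first two parts follow from the Hadamard factorisation and Stirling's formula.

For points, (2) of the lemma gives $S_0(\pi,\pi)\ll B$, so $S_0(\sigma,\pi)\ll B$ by Cauchy–Schwarz. As $|z_\rho|^2\le\operatorname{Re}z_\rho$, the non-trivial zeros contribute $O(B)$ to $\sum|z_\rho|^2$. The trivial zeros contribute $O(m^2r/\eta)=O(r\mathcal L)$. Part (1) then bounds $S_j(\pi,\pi)$.

For a local probe the zeros form at most $m$ vertical progressions of step $2\pi/\log p$. They contribute $O(mr/\eta+mr\log p)=O(r\mathcal L)$. Finally $\Lambda_{\pi,\pi}(p^j)\le2g1_{g\mid j}\,p^j\log p$, so comparison with an integral gives $S_j(\pi,\pi)\ll1+rg\log p\ll B$. ∎

Consider a multiset of zeros with $\sum|z_\rho|^2\ll B$ that contains a zero with $|1-\rho|\le r$. Apply Theorem 4(1) to the $O(B)$ terms with $|z_\rho|\ge\frac1{200}$, and bound the others trivially. If $M/B$ exceeds a large absolute constant, we obtain
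$$\Big|\sum z_\rho^{j+1}\Big|\ge\tfrac12\,100^{-j-1}\quad\text{for some }j\text{ with }M\le j+1\le2M.\tag{4}$$

**Theorem 6.** *There is an absolute constant $\lambda>0$ such that the following hold.*

1. *A subset of $\mathcal A(Q)$ with mutual distances at least $1$ has at most $e^{O(\mathcal L)}$ elements.*
2. *Let $\lambda/\mathcal L\le r\le1$. A probe $\pi$ with $C(\pi)\le Q$ has at most $e^{O(r\mathcal L)}$ zeros in $\mathcal A(Q)$ with $\delta\le r$. For $\sigma\in\mathcal A(Q)$, at most $e^{O(r\mathcal L)}$ primes $p\le Q$ have $\eta_p(\sigma)\le r$.*
3. *Let $(\sigma_1,\delta_1)$ be a zero in $\mathcal A(Q)$ of $\pi\in\mathcal A(Q)$. Then $\delta_1\ge e^{-O(\mathcal L)}$. Suppose that $(\sigma_2,\delta_2)$ is another zero of $\pi$ in $\mathcal A(Q)$ with $\delta_2\ge\delta_1$, or that $(\pi,\delta_2)$ is a zero of a local probe $\sigma_2$ with $C(\sigma_2)\le Q$. Then*
$$\delta_2\mathcal L\ge\lambda\log\big(e+1/(\delta_1\mathcal L)\big).$$

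## 3. Proof of the Theorems

### Proof of Theorem 6

We begin with (3). Let $\epsilon$ be a small absolute constant and $\lambda_0=\epsilon^9$. We claim that $\pi$ has at most one zero in $\mathcal A(Q)$ with $\delta\le\lambda_0/\mathcal L$.

Suppose that $(\sigma_1,\delta_1)$ and $(\sigma_2,\delta_2)$ are two such zeros. Choose $r\in[\lambda_0/(\epsilon\mathcal L),\epsilon/\mathcal L]$ so that each distance between $\pi,\sigma_1,\sigma_2$ is at most $\epsilon r$ or at least $r/\epsilon$. Write $\sigma\sim\sigma'$ in the first case; this is an equivalence relation. On these three points the semidefinite form $\langle\sigma,\sigma'\rangle=\operatorname{Re}S_0(\sigma,\sigma')$ satisfies, by Lemma 5(2),
$$\langle\sigma,\sigma'\rangle\le1_{\sigma\sim\sigma'}+O(\epsilon),\qquad\langle\sigma,\pi\rangle\le1_{\sigma\sim\pi}-1_{\sigma\sim\sigma_1}-1_{\sigma\sim\sigma_2}+O(\epsilon).$$
There are three cases, up to symmetry.

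- If $\sigma_1\sim\pi$, then $\langle\pi,\pi\rangle=O(\epsilon)$ while $\langle\sigma_2,\pi\rangle\le-1+O(\epsilon)$.
- If $\sigma_1\sim\sigma_2\not\sim\pi$, then $\langle\sigma_1,\pi\rangle\le-2+O(\epsilon)$.
- If no two are equivalent, then $2\pi+\sigma_1+\sigma_2$ has squared length at most $-2+O(\epsilon)$.

Each case contradicts semidefiniteness, and the claim follows.

In proving (3) we may assume $\delta_1\le\lambda_0/(3\mathcal L)$, since otherwise it holds for small $\lambda$. Then $\delta_2\ge\lambda_0/\mathcal L$. We cannot have $\sigma_1=\pi_t$ with $t\ne0$. Indeed, $(\pi_{-t},\delta_1)$ would be another zero, and $(1+|t|)^{\operatorname{rank}\pi}\le C(\pi)C(\pi_t)$ would place it in $\mathcal A(Q^3)$, contrary to the claim.

Let $\mathcal P=\{\pi,\sigma_1\}$, a set of one or two points. Writing $\mathcal P$ as an argument means multiplying the $F$'s, or adding the $S_j$'s, over its elements. Every pole of $F_{\mathcal P,\sigma}$ comes with a zero at distance $\delta_1$ to its left. Deleting these pairs changes the formula in Lemma 5(1) by $O(j\delta_1/r)$. We show that if $\delta_2\le1$, then
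$$\delta_1\ge\delta_2e^{-O(\delta_2\mathcal L)}.\tag{5}$$

Suppose first that $F_{\mathcal P,\mathcal P}$ has an undeleted zero within $10^5\delta_2$ of $1$, and take $r=10^5\delta_2$. Since $S_j(\mathcal P,\mathcal P)\ge0$, the undeleted zeros satisfy $\operatorname{Re}\sum z_\rho^{j+1}\le O(j\delta_1/r)$. Theorem 4(2), applied to the numbers $z_\rho^2$, gives $4^{-l}\ll l\delta_1/r$ for some $l\ll B$. This is (5).

Otherwise take $r=\delta_2$. Then $S_j(\mathcal P,\mathcal P)\ll j\delta_1/r+10^{-5j}B$. The zero $1-\delta_2$ of $F_{\mathcal P,\sigma_2}$ is undeleted. So (4) gives some $j$, of the size of a large constant times $B$, with
$$|S_j(\mathcal P,\sigma_2)|\ge\tfrac12100^{-j-1}-O(j\delta_1/r).$$
On the other hand $|S_j(\mathcal P,\sigma_2)|^2\ll B\,S_j(\mathcal P,\mathcal P)$ by Cauchy–Schwarz. Together these give (5).

The functional equation supplies the second zero $(\sigma_1,1-\delta_1)$, so (5) yields $\delta_1\ge e^{-O(\mathcal L)}$. This also settles the case $\delta_2>1$. Part (3) follows, and we now fix $\lambda$.

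For the other parts we need a large sieve. Its weights are of Selberg type, but they are applied to the coefficients of $\log F$.

**Lemma 7.** *There is an absolute constant $A$ with the following property. Let $h\ge1$, let $Q$ be large in terms of $m$ and $h$, and let $\lambda/\mathcal L\le r\le1$. Let $S\subset\mathcal A(Q)$ have mutual distances at least $r$, and $|S|\le e^{h\mathcal L}$. Then for $V\ge A\mathcal L$ and all complex $c_\sigma$,*
$$\sum_{V\le\log N\le V+1/r}\frac1N\sum_{\sigma,\sigma'\in S}c_\sigma\overline{c_{\sigma'}}\Lambda_{\sigma,\sigma'}(N)\ll\frac V{r\mathcal L}\sum_{\sigma\in S}|c_\sigma|^2.$$

*Proof.* Let $Z=e^{A_1\mathcal L}$, with $A_1$ a large absolute constant. Write $F_{\sigma,\sigma}=\sum\lambda_\sigma(N)N^{-s}$, and let $R_\sigma$ be its residue at $1$. Put
$$J_\sigma=\sum_{N\le Z}\frac{\lambda_\sigma(N)}N\log\frac ZN\ge1.$$
Sum $\lambda_\sigma(N)/N$ smoothly over $Z^{1/4}\le N\le Z^{1/2}$, using (3) on $\operatorname{Re}s=\frac12$. The error is absorbed by the term $N=1$, so $J_\sigma\gg R_\sigma\log^2Z$.

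On the line $\operatorname{Re}w=h+3$ consider the measure
$$d\mu_\sigma(w)=\frac{F_{\sigma,\sigma}(1+w)Z^w}{2\pi iJ_\sigma w^2}\,dw.$$
It has total mass $1$, and $\int N^{-w}d\mu_\sigma=0$ for $N\ge Z$. With $F=F_{\sigma,\sigma'}$, define
$$\sum_N\frac{d_{\sigma,\sigma'}(N)}{N^s}=\iint\frac{F(s)F(s+w+\overline{w'})}{F(s+w)F(s+\overline{w'})}\,d\mu_\sigma(w)\,\overline{d\mu_{\sigma'}(w')}.$$
The logarithm of the integrand has the coefficients
$$\frac{\Lambda_{\sigma,\sigma'}(N)}{\log N}(1-N^{-w})\overline{(1-N^{-w'})},$$
which are semidefinite kernels in $(\sigma,w)$ and $(\sigma',w')$. By Schur's product theorem, every term of the exponential series is semidefinite too. So all the matrices $d(N)$ are semidefinite, and so is $d(N)-\Lambda(N)/\log N$ for $N\ge Z$.

Let $\phi\ge1_{[0,1]}$ be smooth and supported in $[-1,2]$. Evaluate $\sum_Nd_{\sigma,\sigma'}(N)N^{-1}\phi(r(\log N-V))$ by moving the contour to $\operatorname{Re}s=-h$. By (3), the new integral is
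$$\ll_{m,h}Z^{2h+6}e^{O(h\mathcal L)}e^{-(h+1)V/2}.$$
This is at most $e^{-(h+1)\mathcal L}$ for a suitable absolute $A$. A pole occurs only if $\sigma'=\sigma_t$, and the Dirichlet series then has residue
$$\frac{R_\sigma}{J_\sigma^2}\sum_{N\le Z}\frac{\lambda_\sigma(N)}N\log^2\frac ZN\le\frac{R_\sigma\log Z}{J_\sigma}\ll\frac1{\mathcal L}.$$
Its contribution is $\ll(r\mathcal L)^{-1}(1+|t|/r)^{-2}$. All absolute row sums of the resulting matrix are therefore $O(1/(r\mathcal L))$. As $\log N\ll V$, the lemma follows. ∎

To prove (1), suppose that $S$ is such a set with $|S|=\lfloor e^{h\mathcal L}\rfloor$. Each $\sigma\in S$ is unramified at some $p\le2\mathcal L$, and there it has a Satake parameter of modulus at least $1$. By Theorem 4(1) there is $j$ with $A\mathcal L\le j\log p\ll\mathcal L$ and $|a_\sigma(p^j)|\ge50^{-j}$. The same pair $(p,j)$ works on a subset of size $\gg|S|/\mathcal L^2$. Apply Lemma 7 to this subset with $r=1$ and $c_\sigma=\overline{a_\sigma(p^j)}$, keeping only the term $N=p^j$. This gives $|S|\le e^{O(\mathcal L)}$ with a constant independent of $h$, which is a contradiction for large $h$.

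To prove (2), note that by Lemma 5(3) an interval of length $r$ on a line carries $O(B)$ of the zeros in question. Discard those within $200r$ of $\pi$. It then suffices to bound a set $S$ of the remaining points with mutual distances at least $r$. By (1), $|S|\le e^{O(\mathcal L)}$.

Let $M$ be a large constant times $B$. By (4), each $\sigma\in S$ has $|S_j(\sigma,\pi)|\gg100^{-j}$ for some $j$ with $M\le j+1\le2M$. At the cost of a factor $O(M)$ we may assume that $j$ is common to all. The terms with $\log N\le A\mathcal L$ contribute $\ll B(erA\mathcal L/j)^j\le1000^{-j}B$. Let $S_j'$ be the rest of the sum.

Choose $|c_\sigma|=1$ with $c_\sigma S_j'(\sigma,\pi)\ge0$. Cauchy–Schwarz, and Lemma 7 on consecutive intervals of length $1/r$, give
$$|S|^2\,100^{-2j}\ll S_j(\pi,\pi)\sum_{\sigma,\sigma'}c_\sigma\overline{c_{\sigma'}}S_j'(\sigma,\sigma')\ll B\,\frac j{r\mathcal L}\,|S|.$$
Hence $|S|\le e^{O(r\mathcal L)}$.

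For the last assertion, each prime in question carries a local probe with the zero $(\sigma,\eta_p(\sigma))$. Probes at different primes are orthogonal. So the same argument applies with the roles of the two arguments exchanged, and with Lemma 5(3) in place of Lemma 7. ∎

### Levels and weights

We turn to Theorem 1. Let $c_0$ be a small absolute constant, and put
$$\kappa=\frac{c_0\theta}m,\qquad T=\frac\lambda{4c_0\theta},\qquad J=\Big\lfloor\frac1{3\kappa}\Big\rfloor.$$
We assume $n\ge1000/\kappa$. Let $k_0$ be large in terms of $n$ and $\theta$. No implied constant depends on $k_0$, and $o(1)$ refers to $k_0\to\infty$.

Choose a point $\tau$ on each line. The points $\tau_\ell$, $\ell\in\mathbb Z$, are called *cells*. The numbers $k\in\frac12+\mathbb Z$ are called *levels*; level $k$ will correspond to integers of size about $e^k$. Put
$$X(\pi)=\kappa k_0+\log C(\pi).$$
A cell $v$ is *bound* at a level $k>0$ if $X(v)\le\kappa k$, which forces $k\ge k_0$. Otherwise it is *free* at level $k$.

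Let $\mathcal B_k=\mathcal A(e^{4\kappa k})$, so that $\mathcal L=4c_0\theta k$. For small $c_0$ and $k\ge k_0/2$, Theorem 6 gives the following.

**(a)** $\mathcal B_k$ contains at most $e^{\theta k/10}$ cells. Zeros in $\mathcal B_k$ of points of $\mathcal B_k$ have $\delta\ge e^{-\theta k/10}$.

**(b)** In the situation of Theorem 6(3) for $\mathcal B_k$, we have $k\delta_2\ge T\log(e+1/(k\delta_1))$.

**(c)** For a probe with $C(\pi)\le e^{4\kappa k}$, the sum of $e^{-\delta k/40}$ over its zeros in $\mathcal B_k$ with $\delta\le1$ is $O(1)$. The part with $\delta k\ge T/2$ is $O(e^{-T/80})$. For $\sigma\in\mathcal B_k$,
$$\sum_{p\le e^{4\kappa k}}e^{-\eta_p(\sigma)k/2}\ll e^{-\eta k/4}.$$

Let $v$ be bound at level $k$. Let $\delta_k(v)$ be the minimum of $1$ and of the $\delta$ in all zeros $(\sigma,\delta)$ of $v$ with $\log C(\sigma)\le2\kappa k$. Put
$$D_k(v)=1+\frac1{k\delta_k(v)},\qquad W_k(v)=\sup_{K\ge k}D_K(v)^{k/K}.$$
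By (a), $1\le D_k\le W_k\le2e^{\theta k/10}$. Here $D_k$ is the cost of an exceptional zero at level $k$, and $W_k$ also anticipates the costs at later levels. Let $W_k^+(v)$ be the maximum of $W_k(u)$ over the cells $u$ bound at level $k$ with $d(u,v)\le3k^3$.

We call $v$ *paired* at level $k$ if $k\delta_k(v)\le T/2$. By (b) the minimum is then attained at a unique zero $(v',\delta_0)$, where possibly $v'=v$. The *remaining zeros* of $(k,v)$ are the zeros of $v$ other than $(v',\delta_0)$, together with the zeros of $v'$ other than $(v,\delta_0)$. If $v$ is unpaired, they are all the zeros of $v$.

**Lemma 8.** *Let $(\sigma,\delta)$ be a remaining zero of $(k,v)$. Let $u$ be bound at a level $K\ge k-2$, with $d(u,\sigma)\le K^4$. Then*
$$D_k(v)\,W_K(u)^{k/K}\le4W_k(v)\,e^{\delta k/40}.$$
*If $K\le k+2$, then also $\delta k>T/2$.*

*Proof.* Let $\pi\in\{v,v'\}$ be the point to which the zero belongs. By (1), $\log C(\sigma)\le\frac32\kappa K$. For $K\le k+2$ this is at most $2\kappa k$. The last assertion then follows from the definition if $v$ is unpaired, and from (b) if it is paired.

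Fix $K'\ge K$ and put $\delta^*=\delta_{K'}(u)$ and $D=D_{K'}(u)$. We must bound $D_k(v)D^{k/K'}$. If $K'\delta^*\ge1$, then $D^{k/K'}\le4$. So assume $K'\delta^*<1$. Shifting along the line, we find a zero $(\pi^*,\delta^*)$ of $\sigma$ in $\mathcal B_{K'}$. The point $\sigma$ also has the zero $(\pi,\delta)$.

If these two zeros differ, (b) gives $K'\delta\ge T\log D$, so $D^{k/K'}\le e^{\delta k/40}$. If they coincide and $v$ is paired, (b) applied to $\pi$ gives $K'\delta_0\ge T\log D$, so $D^{k/K'}\le e^{1/2}$. In all the cases so far we conclude from $D_k(v)\le W_k(v)$.

Suppose finally that they coincide and $v$ is unpaired. Then $\pi=v$ and $D_k(v)\le2$. Since $K'\delta<1$, the last assertion of the lemma shows that $K'\ge k$. Also $D\le D_{K'}(v)$, and so $D^{k/K'}\le W_k(v)$. ∎

### Wave packets

Write $z=x+it=s-\frac12$ and $F^*(z)=\overline{F(-\bar z)}$. Fix even real functions $\chi,\omega$ of Gevrey class $3/2$, supported in $[-1,1]$ and $[-2,2]$ respectively, with $\sum_k\chi(y-k)=1$ and $\omega=1$ on $[-1,1]$. If $\phi$ is $\chi$, $\omega$ or $\omega\chi(\cdot-j)$ with $j\in\mathbb Z$, then
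$$\int\phi(y)e^{\zeta y}dy\ll\exp\big(2|\operatorname{Re}\zeta|-|\operatorname{Im}\zeta|^{1/2}\big).\tag{6}$$
For $F$ holomorphic and bounded in a vertical strip, define
$$F[k,\ell]=\frac1{2\pi i}\int_{(x)}F(z)\int\chi(y-k)e^{(z-i\ell)y}dy\,dz,\qquad\psi_{k,\ell}(z)=\frac1{2\pi}\int\omega(y-k)e^{(i\ell-z)y}dy.$$
If $F=\int e^{-zy}d\mu(y)$, then $F[k,\ell]=\int\chi(y-k)e^{-i\ell y}d\mu(y)$. Fourier series on intervals of length $2\pi$ therefore give
$$F=\sum_{k,\ell}F[k,\ell]\,\psi_{k,\ell}\tag{7}$$
inside the strip. For general $F$, apply this to $Fe^{\epsilon z^2}$ and let $\epsilon\to0$. Note that $\psi_{k,\ell}^*=\psi_{-k,\ell}$.

For a family $F=(F_\tau)$ indexed by the lines, write $F[k,\tau_\ell]=F_\tau[k,\ell]$. For an array $c[k,u]$ and levels $k>0$ and $K\ge4k$, put
$$\|c\|_k=\sum_{u\text{ bound at }k}W_k(u)\,|c[k,u]|,$$
$$\|c\|_{k,K}=\Bigg(\sum_{\substack{u\text{ free at }k\\u\text{ bound at }K}}W_K^+(u)\left|\frac{c[k,u]}{X(u)^{3/5}}\right|^{K/k}\Bigg)^{k/K}.$$
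Let $\mathcal K$ be the set of arrays, indexed by positive levels and cells, such that for all these $k,K$
$$\|c\|_k\le\exp(\theta k-k^{3/4}),\qquad\|c\|_{k,K}\le\exp(\theta k-0.95k^{3/4}).\tag{8}$$
This set is non-empty, convex and compact in the product topology.

Let $v$ be bound at level $k$. If it is paired, put
$$h(y)=\frac{\omega(y-k)}{2\pi(1-e^{-2\delta_0y})},\qquad h'(y)=e^{-\delta_0y}h(y).$$
Otherwise put $h=\omega(y-k)/2\pi$ and $h'=0$. In both cases $h,h'\ll D_k(v)$. Define, for prime powers $N$,
$$b^{k,v}(N)=N^{-1/2}\big(\overline{a_v(N)}\,h(\log N)+\overline{a_{v'}(N)}\,h'(\log N)\big),$$
$$P^{k,v}_\tau(z)=\sum_N\big(\Lambda_{\tau,v}(N)h(\log N)+\Lambda_{\tau,v'}(N)h'(\log N)\big)N^{-1-z}.$$

We evaluate $P^{k,v}_\tau$ by the explicit formula. For $\phi\in C_c^\infty(0,\infty)$, the sum $\sum\Lambda_{\tau,\pi}(N)\phi(\log N)/N$ consists of a term $\int\phi(y)e^{i\gamma y}dy$ if $\pi=\tau_\gamma$, and a term $-\int\phi(y)e^{(i\gamma-\delta)y}dy$ for each zero $(\tau_\gamma,\delta)$ of $\pi$.

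In the paired case, the pole from $v'$ cancels the zero $(v',\delta_0)$ of $v$. The pole from $v$ and the zero $(v,\delta_0)$ of $v'$ combine to give $h-e^{-\delta_0y}h'=\omega(y-k)/2\pi$. In both cases, therefore,
$$P_\tau^{k,v}=\sum_\ell1_{v=\tau_\ell}\,\psi_{k,\ell}+E_\tau^{k,v},\tag{9}$$
where $E^{k,v}$ comes from the remaining zeros. The coefficient $E^{k,v}[k',u]$ vanishes unless $|k'-k|\le2$. Expanding $h$ in a geometric series and using (6), we find
$$E^{k,v}[k',u]\ll D_k(v)\sum_{(\sigma,\delta)\text{ remaining}}\exp\big(-\delta-\delta k'/2-d(\sigma,u)^{1/2}\big).\tag{10}$$

**Lemma 9.** *For $|k'-k|\le2$ and $K\ge4k'$ we have*
$$\|E^{k,v}\|_{k'}\le\big(O(e^{-T/80})+o(1)\big)W_k(v),\qquad\|E^{k,v}\|_{k',K}\ll_{m,\theta}k^{1/2}W_k(v).$$

*Proof.* Write $d=d(\sigma,u)$. Lemma 5(3) with $r=1$, together with (1), gives
$$\sum_{(\sigma,\delta)}e^{-\delta-\sqrt d/2}\ll_mX(u)+k.\tag{11}$$
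If $u$ is bound at level $K$, call a zero *near* if $\delta\le1$ and $d\le K^3$. Near zeros lie in $\mathcal B_K$. Changing the exponent $k/K$ in Lemma 8 by at most $2/K$ costs only an absolute factor.

For the first bound take $K=k'$. By (10), Lemma 8 and (c), the near zeros contribute $O(e^{-T/80}W_k(v))$. By (11), the other zeros contribute $O_m(D_k(v)Ke^{-K/2})$ to each coefficient. This remains negligible after weighting and summing over the cells, by (a).

For the second bound $u$ is free at level $k'$, so $k\ll_{m,\theta}X(u)$. Cauchy–Schwarz and Lemma 5(3) with $r=1/k$, applied to the definition of $P^{k,v}$, give
$$E^{k,v}[k',u]\ll_{m,\theta}D_k(v)(kX(u))^{1/2}.$$
Take the geometric mean of this bound and of the bound from (10) and (11), with weights $\frac45$ and $\frac15$. This yields
$$X(u)^{-3/5}E^{k,v}[k',u]\ll_{m,\theta}D_k(v)\,k^{1/2}\max_{(\sigma,\delta)}\exp\big(-\delta k'/10-\sqrt d/10\big).$$
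Raise this to the power $K/k'$. For a near zero, Lemma 8 gives
$$D_k(v)^{K/k'}W_K^+(u)\le O(W_k(v))^{K/k'}e^{\delta K/20},$$
and the sum of $e^{-\delta K/20-\sqrt d/10}$ over the near zeros and the cells is $O(1)$ by (c). For any other zero, the power of the exponential is at most $e^{-K/10}$. By (a) this outweighs the sum of $W_K^+(u)$ over all $u$. ∎

### The Euler product

Let $c\in\mathcal K$. Sum over the pairs $(k,v)$ with $v$ bound at level $k$ to define
$$b=\sum c[k,v]\,b^{k,v},\qquad P=\sum c[k,v]\,P^{k,v},\qquad E=\sum c[k,v]\,E^{k,v}.$$
By (8) and Cauchy–Schwarz, $P_\tau$ converges absolutely for $x>\theta$. For $j\le J$ put $t_j(p)=jb(p^j)\log p$. This vanishes unless $\log p^j\ge k_0-2$, and $t_j(p)\ll_mp^{j(\theta-\eta)}\log p^j$.

Write $\exp(-\sum_{j\le J}t_j(p)\xi^j/j)=\sum_le_l\xi^l$. Define a semisimple conjugacy class $A_p$ in $\mathrm{SL}_n(\mathbb C)$ by
$$\det(1-A_p\xi)=\sum_{l=0}^J\big(e_l\xi^l+(-1)^n\overline{e_l}\,\xi^{n-l}\big).$$
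As $n>2J$, we have $\operatorname{tr}A_p^j=t_j(p)$ for $j\le J$. The eigenvalues $\alpha$ are permuted by $\alpha\mapsto1/\bar\alpha$. Since $|e_l|\le\varrho^l$ with $\varrho=\max_j|t_j(p)|^{1/j}$, they satisfy
$$|\alpha|\le2\max(1,\varrho).\tag{12}$$

If $\sum_{l=1}^J|e_l|<1$, then all eigenvalues have modulus $1$. Indeed, $\sum_{l\le J}e_l\xi^l$ then has no zero in the closed unit disc, and inside the disc it strictly dominates the other half of the polynomial. This applies when all $t_j(p)$ vanish, and it applies to every $p$ if $\theta<\eta$. At any other prime we have $\log p\ge(k_0-2)/J$, and (12) gives $|\alpha|\le p^\theta$.

Thus $A_p$ is the Satake class of a unitary generic principal series $\Pi_p$. Let $\Pi_\infty$ be induced from the characters $|\cdot|^{i\mu_j}$, where
$$\mu_j=\big(j-\tfrac{n+1}2\big)e^{\kappa k_0}\qquad(1\le j\le n).$$
The resulting $\Pi$ has all the local properties required in Theorem 1. Let $L_\tau(z)$ be the finite part of $L(\frac12+z,\Pi\times\tau)$, and define $R_\tau$ by
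$$\log L_\tau(z)=\sum_{p,j}\frac{\operatorname{tr}A_p^j\;a_\tau(p^j)}{j\,p^{j(1/2+z)}}=P_\tau(z)+R_\tau(z).$$

**Lemma 10.** *The series $R_\tau$ converges absolutely for $x>\theta$. With $\eta'=\min(\theta,\eta)/10$,*
$$\|R\|_k+(\kappa k_0)^{3/5}\|R\|_{k,K}\ll_{n,\theta}e^{(\theta-\eta')k}.$$

*Proof.* If $p$ divides $q_vq_{v'}$ for a cell $v$ bound at level $k$, then $J\log p<k-2$. So the terms with $j\le J$ in $\log L_\tau$ and in $P_\tau$ agree. Hence $R$ is a linear combination of families
$$\Lambda_{\tau,\pi}(p^j)\,p^{-j(1+z)},\qquad\pi=(p,\Delta),\quad j>J,$$
which we call *spikes*. A spike affects level $k$ only if $|j\log p-k|\le1$, and then $k\ge3$ and $p\le e^{4\kappa k}$.

We first bound one spike. Let $\delta(u)\ge\eta$ be the least $\delta$ among the zeros of $\pi$ on the line of $u$. The coefficient of the spike at $(k,u)$ is $O(mke^{-\delta(u)k/2})$. Let $u$ be bound at a level $K\ge k$. By (b), applied to unitary unramified twists of $\Delta$, we have $W_K^+(u)\le e^{\delta(u)K/T}$. A zero attaining $\delta(u)$ lies within distance $5$ of $u$. So (c), and (a) for the cells with $\delta(u)>1$, give
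$$\sum_{u\text{ bound at }K}W_K^+(u)\,e^{-\delta(u)K/2}\ll1.$$
The left side of the lemma is therefore $O(mk)$ for a single spike. It remains to sum the absolute values of the coefficients of the spikes affecting level $k$.

For a point $\sigma$, the term $\Lambda_{\tau,\sigma}(p^j)p^{-j(1+z)}$ is a sum of at most $m$ spikes, with coefficients of modulus at most $p^{-j\eta_p(\sigma)}$. By (8) and (c), the spikes from $P$ have total mass $O_m(e^{(\theta-\eta/4)k})$.

The spikes from $\log L_\tau$ have trivial $\Delta$ and coefficients of modulus at most $|\operatorname{tr}A_p^j|$. This is at most $n$ when $A_p$ is unitary. Otherwise $p$ is large, so $2^j=e^{o(1)k}$, and (12) gives
$$|\operatorname{tr}A_p^j|\le ne^{o(1)k}\Big(1+\sum_{l\le J}|t_l(p)|^{j/l}\Big).$$
There are $O(ke^{4\kappa k})$ pairs $(p,j)$, which deals with the constant terms. Now fix $l$ and $j$, and put $y=lk/j$. Only levels $y+O(1)$ enter $t_l(p)$, and we may assume $y\ge k_0-3$. Minkowski's inequality, (8) and (c) give
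$$\sum_p|t_l(p)|^{j/l}\le\big(O_m(y)\,e^{\theta y}\big)^{j/l}\max_{\sigma\in\mathcal B_k}\sum_pp^{-j\eta_p(\sigma)}\ll e^{(\theta-\eta/4+o(1))k}.$$
Summing over $l$ and $j$ proves the bound. Absolute convergence follows from the same estimates. ∎

### A function with the right functional equation

Fix a line $\tau$, with conductor $q$, archimedean parameters $\nu_l$ and root number $\varepsilon_\tau$. In this part, implied constants may depend on $n$ and $\theta$. Put $s_{lj}=\frac12+z+\nu_l+i\mu_j$ and
$$\Gamma(z)=q^{n(1/2+z)/2}\prod_{l,j}\Gamma_{\mathbb R}(s_{lj}),\qquad\Phi(z)=\prod_{l,j}\frac{s_{lj}}{s_{lj}+1},\qquad\gamma=\varepsilon_\tau^n\frac{(\Gamma\Phi)^*}{\Gamma\Phi}.$$
Since $\det A_p=1$ and $\sum\mu_j=0$, we have $\varepsilon(s,\Pi\times\tau)=(\varepsilon_\tau q^{1/2-s})^n$. As $\Pi$ and $\tau$ are unitary, the required functional equation reads
$$\Gamma L_\tau=\varepsilon_\tau^n\,(\Gamma L_\tau)^*.\tag{13}$$
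The factor $\Phi$ removes the poles of $\Gamma$ near the critical line. Thus $\Gamma\Phi$ is holomorphic and non-zero for $|x|\le5\theta$, while $\Phi^{\pm1}\ll1$ for $x\ge\theta/4$.

Write $X(t)=X(\tau_t)$ and $Y(t)=10X(t)/\kappa$. For each $l$, all but one of the $j$ satisfy
$$|\nu_l+it+i\mu_j|\ge\frac{\max(e^{\kappa k_0},|\nu_l+it|)}{2n}.$$
So Stirling's formula and $n\ge1000/\kappa$ give
$$\gamma(z)\ll e^{-xnX(t)/4}\le e^{-25xY(t)}\qquad(0\le x\le4\theta).\tag{14}$$

We use the free coefficients of $c$ to define
$$G=-\sum_{\tau_\ell\text{ free at }k}c[k,\tau_\ell]\,\psi_{k,\ell},\qquad H=e^G/\Phi.$$
By (6) and (8) the series converges locally uniformly. The function
$$\mathcal Y(z)=\frac{10}\kappa\Big(\kappa k_0+\log q+\sum_l\log(3+\nu_l+z)\Big)$$
is holomorphic for $|x|\le1$ and equals $Y(t)+O(1)$ there. We truncate $H$ as in an approximate functional equation. For $|x|<5\theta$ set
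$$U(z)=\frac1{2\pi i}\int_{(5\theta)}H(\zeta)\exp\big((\zeta-z)\mathcal Y(z)+(\zeta-z)^2\big)\frac{d\zeta}{\zeta-z},\qquad M=U+\gamma U^*.$$
Then $\Gamma\Phi M=\Gamma\Phi U+\varepsilon_\tau^n(\Gamma\Phi U)^*$ satisfies the functional equation (13).

**Lemma 11.** *Let $\theta/2\le\beta\le\theta$. Let either $I=I_0=\mathbb R$, or $I=[\ell-3K^3,\ell+3K^3]$ and $I_0=[\ell-K^3,\ell+K^3]$ with $K\ge Y(\ell)/2$. Suppose that*
$$|c[k,\tau_j]|\le X(j)^{3/5}\exp(\beta k-k^{3/4}/20)\tag{15}$$
*whenever $j\in I$ and $\tau_j$ is free at level $k$. Then*
$$|M/H-1|\le\tfrac12e^{-(x-\beta)Y(t)}\qquad(\beta\le x\le4\theta,\ t\in I_0).$$

Note that by (8), condition (15) always holds with $\beta=\theta$ and $I=\mathbb R$.

*Proof.* Put $\epsilon(t)=(\kappa/X(t))^{1/4}/100$. We claim that
$$G(z)\ll X(t)^{3/5}\qquad\text{for }\beta-\epsilon(t)\le x\le5\theta,$$
where in the second case we require $|t-\ell|\le2K^3$.

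By (6), a term with $j\in I$ is
$$\ll X(j)^{3/5}\exp\big(\epsilon(t)k-k^{3/4}/20-|t-j|^{1/2}\big).$$
If $k\le2X(t)/\kappa$, then $\epsilon(t)k\le k^{3/4}/40$. Otherwise $k<X(j)/\kappa$ and (1) force $k\ll\log(2+|t-j|)$. In both cases the sum is $O(X(t)^{3/5})$. For $j\notin I$ we have $|t-j|\ge K^3$ and $k\le K+O(\log|t-j|)$, so these terms sum to $O(1)$ by (8). This proves the claim, and hence $H^{\pm1}=\exp(O(X(t)^{3/5}))$ in the same region.

Now let $z$ be as in the lemma, and write $X,Y,\epsilon$ for the values at $t$. In the integral defining $U$, move the part with $|\operatorname{Im}\zeta-t|\le X$ to $\operatorname{Re}\zeta=\beta-\epsilon/2$. By (1), it stays in the region of the claim. The residue is $H(z)$, so
$$U-H\ll\exp\big(-(x-\beta+\epsilon/2)Y+O(X^{3/5})\big)+e^{-X^2/2}.$$
Without moving the contour we get $U^*\ll\exp((5\theta+x)Y+O(X^{3/5}))$. Since $x\ge\theta/2$, (14) gives
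$$\gamma U^*\ll\exp\big(-14xY+O(X^{3/5})\big).$$
Finally $\epsilon Y\ge X^{3/4}/10$, and $X\ge\kappa k_0$ is large. The lemma follows on dividing by $H$. ∎

Thus $f_\tau=\log(M/H)$ is holomorphic and bounded for $\theta\le x\le4\theta$. For $k>0$ put
$$d[k,u]=f[k,u]-\overline{f[-k,u]}.$$

**Lemma 12.** *The array $d$ satisfies (8) with both right-hand sides divided by $4$.*

*Proof.* Integrating on $x=4\theta$, and using Lemma 11 with $\beta=\theta$, gives for every level $k$
$$f[k,\tau_\ell]\ll\exp\big(4\theta k-3\theta Y(\ell)\big).\tag{16}$$
If $u=\tau_\ell$ is free at level $k$, then $Y(\ell)\ge5k+5k_0$, so $d[k,u]\ll e^{-5\theta(k+k_0)}$. With (a), this proves the bound for $\|d\|_{k,K}$.

Now let $v=\tau_\ell$ be bound at level $K$. By (16) we have $f[-K,v]\ll e^{-2\theta K}$, and the same bound holds for $f[K,v]$ if $K\le Y(\ell)/2$. These terms contribute $O(1)$ to $\|d\|_K$.

If $K>Y(\ell)/2$, let $\beta\ge\theta/2$ be minimal such that (15) holds on $I=[\ell-3K^3,\ell+3K^3]$. Integrate on $x=\beta$ for $t\in I_0$, and on $x=\theta$ elsewhere. Lemma 11 and (6) give $f[K,v]\ll e^{\beta K}$.

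By (1), each cell $u=\tau_j$ with $j\in I$ is bound at level $K$, and is free only at levels $k\le K/4$. Moreover $W_K(v)\le W_K^+(u)$. The minimality of $\beta$ gives
$$e^{\beta K}\le e^{\theta K/2}+\sum_{k,u}\left|\frac{c[k,u]\,e^{k^{3/4}/20}}{X(u)^{3/5}}\right|^{K/k},$$
where $u$ runs over these cells and $k$ over the levels at which $u$ is free. Multiply by $W_K(v)$ and sum over $v$. Each $u$ occurs $O(K^3)$ times. By (a) and (8), the total is
$$\ll e^{7\theta K/10}+K^3\sum_{k\le K/4}\exp\big(\theta K-0.9Kk^{-1/4}\big)\ll\exp\big(\theta K-1.2K^{3/4}\big).$$
As $K\ge k_0$ is large, the lemma follows. ∎

### The fixed point

Send $c\in\mathcal K$ to the array
$$(k,u)\longmapsto d[k,u]-E[k,u]-R[k,u].$$
We check that it lies in $\mathcal K$. By Lemma 9 and (8), $E$ satisfies (8) with the right-hand sides halved, provided that $c_0$ is a small enough absolute constant and $k_0$ is large. Here we use that $E[k,u]=0$ for $k<k_0-2$. By Lemmas 10 and 12, $R$ and $d$ each use at most a quarter of the right-hand sides.

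Each $b(N)$ depends on finitely many coordinates of $c$. All the other series and integrals are dominated uniformly on $\mathcal K$. So the map is continuous in the product topology, and the Schauder–Tychonoff theorem gives a fixed point $c$. Let $\Pi$ be the corresponding representation.

Fix a line $\tau$. Multiply the fixed point equation by $\psi_{k,\ell}$ and sum over $k>0$ and $\ell$. The coefficients of $E_\tau$ and $R_\tau$ vanish at negative levels. So (7) and (9) give, for $\theta<x<4\theta$,
$$\log L_\tau=P_\tau+R_\tau=G+\sum_{k>0,\,\ell}d[k,\tau_\ell]\,\psi_{k,\ell}=G+f_\tau-f_--f_-^*,$$
where $f_-=\sum_{k<0,\,\ell}f_\tau[k,\ell]\psi_{k,\ell}$. By (16), $f_-+f_-^*$ is holomorphic and bounded for $|x|\le3\theta$, and it is invariant under $*$. Therefore
$$\Gamma L_\tau=\Gamma\Phi M\exp(-f_--f_-^*)$$
continues holomorphically to $|x|\le3\theta$ and satisfies (13) there. It is bounded in that strip, because $U$ grows polynomially and $\Gamma\Phi$ decays exponentially.

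For $x\ge2\theta$ the series for $\log L_\tau$ converges absolutely. So $\Gamma L_\tau$ is holomorphic there and bounded in vertical strips. Equation (13) now extends it to an entire function bounded in vertical strips. Every cuspidal representation of rank at most $m$ has the form $\tau\otimes|\det|^w$ for one of our $\tau$ and some $w\in\mathbb C$. This proves assertion (1) of Theorem 1.

For assertion (2), take $\tau$ trivial. The absolute convergence of $\log L_\tau$, together with $|\operatorname{tr}A_p^j|\le np^{j\theta}$, shows that
$$\sum_{p,j}\frac{|\operatorname{tr}A_p^j|^2}{j\,p^{js}}$$
converges for $\operatorname{Re}s>\frac12+2\theta$.

Suppose that $\Pi$ were quasi-automorphic. By [L], outside a finite set $S$ of places its Satake parameters would be those of an isobaric sum of representations $\pi_l\otimes|\det|^{s_l}$, with $\pi_l$ unitary cuspidal and $s_l$ real. Since $\det A_p=1$, we have $\min s_l\le0$. The exponential of the series above, taken over $p\notin S$, would be
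$$\prod_{l,l'}L^S(s+s_l+s_{l'},\pi_l\times\tilde\pi_{l'}).$$
By [JS, Sh] this product has a pole at $s=1-2\min s_l\ge1$, which is a contradiction. Theorem 1 follows with $C=1000/c_0$. ∎
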